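\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbf{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\sav}{\operatorname{sav}}
\newcommand{\avg}{\operatorname{avg}}

\begin{document}
\title{\Large Perfect Matchings in $\Theta(n\log(2n/d))$ Time in Regular Bipartite Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how quickly a randomized algorithm can find a perfect matching in a
simple $d$-regular bipartite graph with $2n$ vertices, given as adjacency
arrays. The best bound known has been $O(n\min\{d,\log n\})$. We give an
algorithm with expected running time $O(n\log(2n/d))$. This is $o(n\log n)$
when $d=n^{1-o(1)}$, and it is $O(n)$ when $d=\Omega(n)$.

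We also show that every bounded-error algorithm needs expected time
$\Omega(n\min\{d^{\gamma},\log(2n/d)\})$, where $\gamma>0$ is an absolute
constant. The complexity of the problem is therefore $\Theta(n\log(2n/d))$ for
all degrees above a fixed power of $\log n$. In particular, the $O(n\log n)$
expected time of the random walk algorithm of Goel, Kapralov, and Khanna is
optimal as a function of $n$.
\end{abstract}

\section{Introduction}

Let $G=(P,Q,E)$ be a simple bipartite graph with $|P|=|Q|=n$ in which all
vertices have degree $d$. Hall's theorem guarantees a perfect matching, and
finding one is a basic step in edge coloring and switch scheduling. We assume
that each vertex has an array listing its neighbors in arbitrary order. Reading
an entry (a \emph{probe}) and drawing a random integer take unit time.

The Hopcroft-Karp algorithm~\cite{hk} solves the problem in $O(n^{1.5}d)$ time
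without using regularity. Time $O(nd)$ was reached by Gabow and Kariv~\cite{gk}
when $d$ is a power of two, and by Cole, Ost, and Schirra~\cite{cos} in general.
Goel, Kapralov, and Khanna then showed that most of the input can be left unread.
Uniform sampling gives $\tilde O(n^{1.75})$ time~\cite{gkk1}, and two-stage
sampling gives $O(\min\{nd,n^2\ln^3 n/d\})$~\cite{gkk2}, the result that is our
starting point. The same authors later obtained $O(n\log n)$ using alternating
random walks~\cite{gkk3}, and this has remained the best sublinear bound; see
the recent history in~\cite{dhp}. For \emph{random} graphs, Nenadov, Steger, and
Su~\cite{nss} achieve $O(n)$ time with high probability.

On the negative side, deterministic algorithms need $\Omega(nd)$ time for
$d<n/8$~\cite{gkk3}. The journal version of~\cite{gkk3} also rules out
$o(n\log n)$ time \emph{with high probability} on multigraphs. That statement
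concerns the tail of the running time. We know of no earlier superlinear lower
bound on the expected time.

\paragraph{Our Results and Techniques:}
We improve the upper bound and prove a lower bound that matches it for all but
the smallest degrees.

\begin{theorem}\label{thm:upper}
For all $1\le d\le n$, a Las Vegas algorithm finds a perfect matching in a simple
$d$-regular bipartite graph in expected time $O(n\log(2n/d))$.
\end{theorem}

\begin{theorem}\label{thm:lower}
There is an absolute constant $\gamma>0$ such that, for all $1\le d\le n$, any
algorithm that outputs a perfect matching with probability at least $2/3$ on every
simple $d$-regular bipartite graph with $2n$ vertices has worst-case expected
time $\Omega(n\min\{d^{\gamma},\log(2n/d)\})$.
\end{theorem}

\begin{corollary}
For $(\log n)^{1/\gamma}\le d\le n$, the randomized complexity of finding a perfect
matching in a simple $d$-regular bipartite graph is $\Theta(n\log(2n/d))$.
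\end{corollary}

For smaller $d$ our bounds are not tight: the complexity lies between
$\Omega(nd^\gamma)$ and $O(n\min\{d,\log n\})$. We have not tried to optimize
constants.

The walk of~\cite{gkk3} spends $O(n)$ time to halve the number of unmatched
vertices, so we can afford only $O(\log(2n/d))$ such halvings. For the others we
use the idea of~\cite{nss} of representing an unmatched vertex by many sampled
neighbors, which makes it easier to hit. In an arbitrary regular graph this does
not help a walk cross a sparse cut. We show, however, that the first few halvings
already carry nearly all the flow that must cross a given cut. We then divide the
unmatched vertices into groups that can be matched without crossing any cut that
is sparse relative to the size of the group.

For the lower bound we nest two hard instances so that their costs per vertex add.
The obstacle is that probes spent on the inner instance also reveal edges of the
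outer one. We prove a \emph{shielding lemma}, which shows that after a small
blow-up with hidden vertex names such incidental edges are nearly useless. Each
nesting then roughly squares the size and doubles the cost per vertex. A second
construction brings the degree down to a power of $\log n$.

\paragraph{Organization:}
Section~\ref{sec:prelim} collects facts about alternating walks, and
Section~\ref{sec:algo} proves Theorem~\ref{thm:upper}.
Section~\ref{sec:sampling} gives a lower bound for doubly stochastic matrices,
from which Section~\ref{sec:graphs} derives Theorem~\ref{thm:lower}. Parameter
names are local to each section.

\section{Preliminaries}\label{sec:prelim}

We write $t_+=\max\{t,0\}$. For $S\subseteq P\cup Q$, let $w(S)$ be the number of
edges leaving $S$, divided by $d$. The \emph{energy} of
$z:P\cup Q\to\mathbb R$ is $\En(z)=\frac1d\sum_{uv\in E}(z_u-z_v)^2$. Given a
matching, the unmatched vertices of $P$ are \emph{sources} and those of $Q$ are
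\emph{sinks}.

\subsection{Alternating Walks}

The following lemma is standard; its second part underlies the Dirichlet principle
for non-reversible chains (see~\cite{gl}). Appendix~\ref{app:exc} has a proof.

\begin{lemma}\label{lem:exc}
Let $\Pi$ be a finite doubly stochastic chain and $X$ a nonempty set of states.
Start one walk at each state of $X$ and stop it when it returns to $X$.
\begin{enumerate}
\item In expectation, summed over all walks, each state is left at most once and
entered at most once.
\item Let $B\subseteq X$, and let $h(u)$ be the probability that the chain started
at $u$ visits $X$ and does so first in $B$, counting time $0$. The expected number
of walks from $X\setminus B$ that stop in $B$ is
$\frac12\sum_{u,u'}\Pi(u,u')(h(u)-h(u'))^2$.
\end{enumerate}
\end{lemma}

Extend the current matching to a bijection $M^*:Q\to P$ by pairing sinks with
sources arbitrarily. The \emph{alternating chain} moves from $u\in P$ to $M^*(v)$,
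where $v$ is a random neighbor of $u$. It is doubly stochastic. A \emph{basic
augmentation}~\cite{gkk3} runs this chain from a uniformly random source until it
picks a sink, erases loops, and augments along the resulting path.

Suppose there are $k$ sources, and apply Lemma~\ref{lem:exc} to the set of sources.
The expected time is $O(n/k)$. In expectation each edge is picked at most $1/(kd)$
times, and each matching edge is followed back at most $1/k$ times. Each sink is
reached with probability at most $1/k$, so \emph{the sink is also uniformly
distributed}.

\subsection{Imbalance of a Cut}

Let $g(S)$ be the number of sources in $S$ minus the number of sinks in $S$.

\begin{lemma}\label{lem:imb}
Starting from the empty matching, perform basic augmentations until $K=\delta n\ge1$
sources remain. Each vertex is then unmatched with probability $\delta$, and every
fixed set $S$ satisfies $\E|g(S)|\le 2\delta w(S)+\delta^{-2}$.
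\end{lemma}
\begin{proof}
Each augmentation removes a uniform source and a uniform sink, which gives the
first claim. Put $w=w(S)$, and let $g_k$ be the value of $g(S)$ when $k$ sources
remain. The conditional mean of $g_{k-1}$ is $(1-1/k)g_k$, so $g_k/k$ is a
martingale as $k$ decreases. Regularity gives $|g_n|\le w$.

Every matching edge was picked by an earlier walk, so the expected number of
matching edges leaving $S$ is always at most $w\ln(1/\delta)$. The imbalance changes
by at most one in an augmentation, and only if the walk crosses the cut. This has
probability at most $w(1+\ln(1/\delta))/k\le w/(\delta k)$. Hence
\[
\operatorname{Var}(g_K)\le K^2\sum_{k>K}\frac{w}{\delta k(k-1)^2}\le \frac w\delta ,
\]
and $\E|g_K|\le\delta w+\sqrt{w/\delta}\le2\delta w+\delta^{-2}$.
\end{proof}

\section{An $O(n\log(2n/d))$ Time Algorithm}\label{sec:algo}

Let $r=n/d$ and $q=2\lceil Cr\ln(2r)\rceil$, where $C$ is a large constant. The
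constants hidden in bounds expressed through $q$ do not depend on $C$. If
$n<q^{100}$, basic augmentations alone take $O(n\log q)$ time. Assume therefore that
$n\ge q^{100}$, and set $K=\lfloor n/q^{16}\rfloor$ and $\delta=K/n$. The algorithm
has six steps.

\begin{description}
\item[(S1)] Choose independent uniform vertices $a_1,\dots,a_q$, half from each
side, and read their neighborhoods. The $i$th \emph{hub} is
$H_i=N(a_i)\setminus\bigcup_{j<i}N(a_j)$. To find the \emph{label} of a vertex $v$,
sample pairs of neighbors of $v$, with replacement, until both lie in the same hub,
and take the index of that hub. Labels are computed when first needed and then
stored. In the analysis we regard them all as drawn now.

\item[(S2)] Sample $\lceil n/q\rceil$ uniform edges. Let $\hat w(i,j)$ be $q$ times
the number of them whose ends have labels $i$ and $j$.

\item[(S3)] Perform basic augmentations until $K$ sources remain. Label the sources
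and sinks.

\item[(S4)] Start with each label in its own part, and repeatedly merge the two parts
joined by the largest value $\hat w(i,j)$, until one part remains. After each merge,
pair up as many still unpaired sources and sinks with labels in the new part as
possible. The pairs with source label $i$ and sink label $j$ form the \emph{group}
$(i,j)$. Its \emph{size} is the number of its sources that are still unmatched.

\item[(S5)] While some group has size at least $\delta^{-3}$, run a phase, described
below, on a largest group.

\item[(S6)] Complete the matching by basic augmentations.
\end{description}

\paragraph{A phase:}
Let the group have size $k$. Put $s=\lceil(n/k)^{1/4}\rceil$ and $\alpha=\sqrt{k/n}$.
Each of its $k$ sources and $k$ sinks in turn samples up to $\lceil64s/\alpha\rceil$
neighbors. It \emph{claims} those that are matched, unclaimed, and in the hub given
by its own label. Once it has claimed $s$ vertices it stops and is \emph{ready}.
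If fewer than $k/2$ sources or fewer than $k/2$ sinks are ready, we erase the claims
and try again.

We then make $\lfloor k/4\rfloor$ augmentations. Let $A\subseteq P$ consist of the
current partners of the vertices claimed by ready sources, and let $B\subseteq P$
consist of the vertices claimed by ready sinks. A \emph{trial} starts at a uniform
$u\in A$. If $u\in B$, it succeeds at once. Otherwise it follows the alternating chain
until it picks a sink or returns to $A\cup B$, and it succeeds if it stops in $B$.
We repeat trials until one succeeds. Erasing loops and attaching the two claiming
vertices gives an augmenting path from a source of the group to a sink of the group.
We augment, and discard these two vertices with their claims. Throughout the phase,
$|A|,|B|\ge sk/4$.

\subsection{Hubs and Energy}

Let $\bar z_i$ be the mean of $z$ over $N(a_i)$. Let $w(i,j)$ be the number of edges
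whose ends have labels $i$ and $j$, divided by $d$.

\begin{lemma}\label{lem:hubs}
With probability at least $0.95$, the hubs cover all but $d/2$ vertices, and for
all $z$ and all $i\ne j$,
\begin{gather}
\sum_{v\in H_i}(z_v-\bar z_i)^2=O(q)\,\En(z),\label{eq:hub}\\
w(i,j)(\bar z_i-\bar z_j)^2=O(q^4)\,\En(z),\label{eq:pair}\\
\hat w(i,j)\le4w(i,j)+q^2,\qquad w(i,j)\le2\hat w(i,j)+q^2.\label{eq:est}
\end{gather}
\end{lemma}
\begin{proof}
We show that each of the four claims fails with probability at most $0.01$ when the
earlier ones hold. The expected number of uncovered vertices is at most
$2ne^{-q/(2r)}\le d/200$, which gives the first.

For~\eqref{eq:hub} we use a smoothed form of the trace identity for effective
resistances (see~\cite{ss}). Let $W$ be the adjacency matrix divided by $d$, and
$L=I-W$, so that $\En(z)=z^TLz$. For an edge $e=av$ put $b_e=\mathbf1_a-\mathbf1_v$
and $\rho_e=b_e^TWL^+Wb_e$. The vector $Wb_e$ is in the range of $L$. So for $y=Wz$,
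Cauchy-Schwarz gives $(y_a-y_v)^2\le\rho_e\En(z)$. Since $\sum_eb_eb_e^T=dL$ and
$G$ is simple,
\[
\sum_e\rho_e=d\operatorname{tr}(WL^+WL)\le d\operatorname{tr}(W^2)=2n .
\]
Now $y_a$ is the mean of $z$ over $N(a)$, and $\|z-y\|^2=\|Lz\|^2\le2\En(z)$. Thus
\[
\sum_{v\in N(a)}(z_v-y_a)^2\le\Bigl(4+2\sum_{e\ni a}\rho_e\Bigr)\En(z).
\]
The factor in parentheses does not depend on $z$, and its mean over either side is
at most $8$. Markov's inequality gives~\eqref{eq:hub}.

Put $p(v,i)=|N(v)\cap H_i|/d$. By the covering property $\sum_ip(v,i)\ge1/2$, so
$\sum_ip(v,i)^2\ge1/(4q)$. A label therefore takes $O(q)$ expected time to compute,
and $v$ receives label $i$ with probability
\begin{equation}\label{eq:label}
\pi_v(i)\le4q\,p(v,i)^2 .
\end{equation}
In particular $\pi_v(i)\le4q\,p(v,i)$, so by~\eqref{eq:hub},
\[
\sum_u\pi_u(i)(z_u-\bar z_i)^2\le\frac{4q}{d}\sum_{v\in H_i}\sum_{u\in N(v)}
\bigl(2(z_u-z_v)^2+2(z_v-\bar z_i)^2\bigr)=O(q^2)\En(z).
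\]
If $i$ is a label of $P$ and $j$ is a label of $Q$, then, given the hubs,
$\E w(i,j)=\frac1d\sum_{uv\in E}\pi_u(i)\pi_v(j)$. In the term for $uv$, write
$\bar z_i-\bar z_j=(\bar z_i-z_u)+(z_u-z_v)+(z_v-\bar z_j)$. This yields
$(\bar z_i-\bar z_j)^2\,\E w(i,j)=O(q^2)\En(z)$. With probability $0.99$ we have
$w(i,j)\le100q^2\,\E w(i,j)$ for all pairs, which gives~\eqref{eq:pair}. For two
labels of the same side, $w(i,j)=0$.

Finally, given the labels, $\hat w(i,j)/q$ is binomial with mean between $w(i,j)/q$
and $2w(i,j)/q$. By Chernoff bounds,~\eqref{eq:est} fails with probability at most
$q^2e^{-\Omega(q)}$.
\end{proof}

\subsection{Properties of the Groups}

Write $p_v=p(v,i)$, where $i$ is the label of $v$.

\begin{lemma}\label{lem:groups}
With probability at least $0.9$, the conclusions of Lemma~\ref{lem:hubs} hold
together with the following.
\begin{enumerate}
\item The sum of $p_v^{-2}$ over the vertices left unmatched by (S3) is at most $n/4$.
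\item Every group $(i,j)$ of initial size $k_0\ge\delta^{-3}$ satisfies
$(\bar z_i-\bar z_j)^2=O(q^9\delta/k_0)\,\En(z)$ for all $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Step (S3) is independent of the labels and of the parts formed in (S4).
By~\eqref{eq:label}, $\E p_v^{-2}\le4q^2$. The sum in the first claim thus has mean
at most $8q^2\delta n$, and Markov's inequality applies.

Identify a part with the set of vertices carrying its labels. Fewer than $2q$ parts
ever occur. By Lemma~\ref{lem:imb}, with probability $0.99$ they all satisfy
$|g(S)|\le200q(2\delta w(S)+\delta^{-2})$.

Between merges, a part $S$ contains $|g(S)|$ unpaired vertices, all sources or all
sinks. So group $(i,j)$ is formed at the merge that first joins $i$ and $j$, and
$k_0\le|g(S)|$ for a part $S$ taking part in that merge. Let $\mu$ be the value of
$\hat w$ that caused the merge. All values of $\hat w$ leaving $S$ are at most $\mu$,
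so $w(S)\le q^2(2\mu+q^2)$ by~\eqref{eq:est}. Hence
\[
k_0=O(q^3\delta\mu+q^5\delta+q\delta^{-2}).
\]
As $k_0\ge\delta^{-3}$, it follows that $\mu=\Omega(k_0/(q^3\delta))$, and in particular
$\mu\ge2q^2$. The merge values are non-increasing, so $i$ and $j$ are joined by a path
of fewer than $q$ label pairs with $\hat w\ge\mu$, and hence with $w\ge\mu/8$.
Applying~\eqref{eq:pair} along this path gives
$(\bar z_i-\bar z_j)^2=O(q^6/\mu)\En(z)$.
\end{proof}

\subsection{Runtime Analysis}

\begin{lemma}\label{lem:phase}
Assume the conclusions of Lemma~\ref{lem:groups}. A phase on a group of current size
$k$ and initial size $k_0$ takes expected time
$O\bigl(qn(k/n)^{1/4}+q^9\delta nk/k_0\bigr)$.
\end{lemma}
\begin{proof}
The group is a largest one, so there are at most $q^2k$ sinks altogether. Also
$s\ge q^4$, because $k\le\delta n$.

At most $\alpha^2n/4=k/4$ unmatched vertices have $p_v<\alpha$. Every other one has
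at least $\alpha d$ neighbors in its hub. Of these, at most
$(s+q^2)k\le4\alpha n/q^4\le\alpha d/2$ are claimed or unmatched. By Markov's
inequality such a vertex fails to become ready with probability at most $1/32$. So
with probability at least $3/4$ at most $k/4$ of them fail. Claiming thus takes
expected time $O(ks/\alpha)=O(n(k/n)^{1/4})$.

Consider one augmentation for group $(i,j)$. By Lemma~\ref{lem:exc} with
$X=A\cup B$, a trial takes expected time $O(n/|A|)$. If $|A\cap B|\ge|A|/2$, the
expected time until a success is $O(n/(sk))$.

Otherwise, take $h$ from Lemma~\ref{lem:exc}, and set $z_u=h(u)$ on $P$ and
$z_v=h(M^*(v))$ on $Q$. The expected number of walks from $A\setminus B$ that stop
in $B$ is $\En(z)/2$. The function $z$ is $0$ on at least $sk/8$ vertices of $H_i$
and $1$ on at least $sk/4$ vertices of $H_j$. By~\eqref{eq:hub} and
Lemma~\ref{lem:groups},
\[
1\le3\bigl(\bar z_i^2+(\bar z_i-\bar z_j)^2+(1-\bar z_j)^2\bigr)
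=O\Bigl(\frac q{sk}+\frac{q^9\delta}{k_0}\Bigr)\En(z).
\]
In particular $\En(z)=\Omega(q^3k)$, so $\En(z)\ge4q^2k$. By the first part of
Lemma~\ref{lem:exc}, at most $q^2k$ of the walks pick a sink, in expectation. A
trial therefore succeeds with probability at least $\En(z)/(4|A|)$. By Wald's
identity the augmentation takes expected time
$O(n/\En(z))=O(qn/(sk)+q^9\delta n/k_0)$. Multiplying by $k/4$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Condition on the event of Lemma~\ref{lem:groups}. Step (S1) takes
$O(n+qd)=O(n\log(2r))$ time. Steps (S2) and (S4) take $O(n)$ expected time.
Step (S3) takes $O(n\log(1/\delta))$. Step (S6) starts with at most $q^2\delta^{-3}$
sources and takes $O(n\log q)$.

In (S5) the size of a group falls geometrically from one of its phases to the next.
Summing Lemma~\ref{lem:phase} over phases and over at most $q^2$ groups gives
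$O(q^3\delta^{1/4}n+q^{11}\delta n)=O(n)$. Selecting the groups costs
$O(q^4\log n)=O(n)$.

The conditional expected time is thus $O(n\log(2r))$. We cut the algorithm off at
ten times this bound and restart it if necessary. Each attempt succeeds with
probability at least $0.8$.
\end{proof}

\section{A Lower Bound for Doubly Stochastic Matrices}\label{sec:sampling}

\subsection{Instances and Savings: Definitions and Properties}

An \emph{instance} $I$ has a fixed set $V$ of nodes, each a \emph{relay}, a
\emph{source}, or a \emph{sink}, and a random doubly stochastic matrix $x$. The rows
are indexed by the relays and sources, and the columns by the relays and sinks.
Sources and sinks are called \emph{terminals}. We write $m$ for the number of rows,
$\epsilon m\ge1$ for the number of sources, and $D$ for a common denominator of all
possible entries. Thus $|V|=(1+\epsilon)m$.

An algorithm knows the law of $x$. A probe of row $a$ reveals the edge $(a,b)$ with
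probability $x_{ab}$, and columns are probed in the same way. At the start the
algorithm receives a \emph{free sample of rate $\Phi$}, in which the edges $(a,b)$
appear independently, each a Poisson number of times with mean $\Phi x_{ab}$. The
instance is \emph{solved} when each connected component of the revealed edges,
ignoring directions, has equally many sources and sinks. Revealing a perfect
matching of rows to columns solves it.

\begin{definition}
Let $T$ be the number of probes made until $I$ is solved, with $T=\infty$ if it never
is. The \emph{saving} $\sav(I,\Phi,F)$ is the supremum of $\E(F-T/m)_+$ over all
algorithms with a free sample of rate $\Phi$.
\end{definition}

To bound a saving we may stop the algorithm after $Fm$ probes, and we may discard an
event of probability $p$ at a cost of $pF$. The main result of this section is the
following.

\begin{theorem}\label{thm:sampling}
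For every sufficiently large integer $B$ there are an instance $I$ and a number
$F=\Theta(\log B)$ such that $m,D\le B^{O(1)}$, $\epsilon\le B^{-3}$, and
$\sav(I,B^2,F)\le\frac{63}{64}F$.
\end{theorem}

The construction repeats one operation. Let $Z$ be a random doubly stochastic matrix
with $M$ rows, on nodes as above but possibly without terminals. The
\emph{substitution} $I[Z]$ replaces each node $a$ of $I$ by a \emph{block}, an
independent copy of $Z$ scaled by $1-1/M$. We call this weight \emph{internal}, and
add the following \emph{external} weight:
\begin{itemize}
\item $x_{ab}/M^2$ from each row of block $a$ to each column of block $b$;
\item if $a$ is a source of $I$, $1/M$ from a new source to each column of block $a$;
\item if $a$ is a sink of $I$, $1/M$ from each row of block $a$ to a new sink.
\end{itemize}
The result is doubly stochastic and has $(1+O(\epsilon))mM$ rows. A probe in a block
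is external with probability exactly $1/M$. We tell the algorithm which edges are
external, as this can only help it.

\subsection{Adding Two Lower Bounds}

\begin{lemma}\label{lem:product}
Let $F\ge1$ be an integer, let $\Phi\ge12F$, and let $Z$ be the disjoint union of $K$
independent copies of $I$. Then
\[
\sav(I[Z],\Phi/3,2F)\le2\sav(I,\Phi,F)
+O\bigl(F\Phi/K+F\epsilon+\sqrt{F\epsilon}+e^{-\Phi/12}\bigr).
\]
\end{lemma}
\begin{proof}
Here $M=Km$. Run an algorithm until it solves $I[Z]$ or has made $2F$ probes per row.
Let $T_\tau$ be the number of probes in the inner copy $\tau$. Call the first $Fm$
probes in each copy \emph{light} and the later ones \emph{heavy}, and let $H$ count
the heavy probes. If the run solves $I[Z]$, its contribution to the saving is at most
\begin{equation}\label{eq:split}
\avg_\tau(F-T_\tau/m)_+ +\bigl(F-H/(mM)\bigr)_+ +O(F\epsilon).
\end{equation}
We bound the expectations of the first two terms over such runs.

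\emph{The inner term.} A copy that meets no revealed external edge must itself be
solved. An algorithm for that copy can simulate everything else, so this case
contributes at most $\sav(I,\Phi,F)$. The expected number of revealed external edges
between blocks is $O(\Phi m)$, and the new terminals meet only an $O(\epsilon)$
fraction of the copies. The expected fraction of copies that meet an external edge is
thus $O(\Phi/K+\epsilon)$, and each contributes at most $F$.

\emph{The outer term.} We simulate the run with access to the outer instance,
generating the inner copies ourselves. Split the outer free sample into three
independent samples of rate $\Phi/3$. The first provides the free external edges. The
second, sorted by row, provides external answers to light row probes, and the third
does the same for columns. We probe the outer instance when a heavy probe is external
or a supply has run out. Each block has equally many sources and sinks, so solving
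$I[Z]$ solves the outer instance.

The demand $X$ on one supply is dominated by a binomial variable of mean $F$. The
supply $X'$ is an independent Poisson variable of mean $\Phi/3$. Hence
$\E(X-X')_+\le\E2^{X-X'}\le e^{F-\Phi/6}\le e^{-\Phi/12}$. If $Y$ counts the external
heavy probes, then $Y-H/M$ is a stopped martingale of variance $O(Fm)$. The number
$T'$ of outer probes therefore satisfies
\[
\E(T'-H/M)_+=O\bigl(\sqrt{Fm}+me^{-\Phi/12}\bigr).
\]
Since $1/m\le\epsilon$, the second term of~\eqref{eq:split} contributes at most
$\sav(I,\Phi,F)+O(\sqrt{F\epsilon}+e^{-\Phi/12})$.
\end{proof}

\subsection{The Shielding Lemma}

Lemma~\ref{lem:product} lowers the rate of the free sample that can be tolerated. We
now restore it. Let $I^{(N)}$ be obtained by substituting the identity matrix on $N$
relays into $I$ and then permuting the names of all relays uniformly at random.

\begin{lemma}\label{lem:shield}
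Let $1\le F\le\Phi\le\Psi$, where $\Psi\ge\ln m$ is an integer, and let $N\ge\Psi^6$.
Then
\[
\sav(I^{(N)},\Psi,F)\le\sav(I,\Phi,F)+O(F^2/\Phi+\epsilon\Psi).
\]
\end{lemma}
\begin{proof}
We simulate an algorithm for $I^{(N)}$, stopped after $F$ probes per row, with access
to $I$. The \emph{type} of a relay is the node whose block contains it. A \emph{link}
is an external edge between relays. Internal edges are loops, and we generate them
ourselves. The free sample has a Poisson number $\Lambda$ of links, with mean $\Psi m$.
Given $x$, their type pairs are independent with law $x/m$. We will avoid determining
most of these pairs. Put $k=\Psi^2$.

\begin{enumerate}
\item \emph{Drawing relays.} Give each type a stream of independent uniform indices in
$\{1,\dots,N\}$. Whenever a random relay of that type is needed, we \emph{draw} the
next index. The ends of the free links are drawn first, and all other draws are
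\emph{late}. A relay receives a uniform unused name when it first appears. If the
algorithm probes an unused name and the answer is external, that name is given to a
uniform unnamed relay. We find one by repeatedly drawing from a uniform type. This
describes the true process.

\item \emph{Hidden links.} Every type is \emph{open} or \emph{closed}. Before the
algorithm sees anything, we open the terminals of $I$ and the types whose first $2k$
indices are not distinct. Any other type is opened just after its $k$th late draw. A
free link is \emph{hidden} as long as both its types are closed and neither end has
been probed with an external answer.

Say that \emph{overflow} occurs if some type has more than $k$ ends of free links.
The number of free links meeting a type is Poisson with mean at most $2\Psi$, so
overflow has probability at most $2me^{2\Psi}2^{-k/2}=O(1/\Psi)$. Without overflow,
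every draw from a closed type yields a new relay. We pass to the process that always
treats these draws as new, and assigns their indices only when the type is opened.
The two processes agree unless overflow occurs.

In the new process, the history depends on the types of the hidden links only through
the fact that they are closed. Let $C$ be the set of closed types and $R=V\setminus C$.
Given $x$ and the history, the hidden type pairs are therefore independent, with law
$x_{ab}/x(C,C)$ on $C\times C$. Here $x(C,C)$ is the total weight of $C\times C$.

\item \emph{The simulation.} We abort if $\Lambda>2\Psi m$ or $|R|>m/8$. Let $\mu$ be
$m$ minus the number of rows in $R$ minus the number of columns in $R$. Then $\mu$ is
known, $\mu\ge3m/4$, and $x(C,C)=\mu+x(R,R)$. We use $I$ in three ways.

(a) When an end of a hidden link is probed with an external answer, we need the types
of that link. We read unused edges of the free sample of $I$, in random order, until
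one lies in $C\times C$. This takes at most $4/3$ edges in expectation. We abort if
the edges run out.

(b) To produce an external answer at a relay of known type, we make at most one probe
of $I$. Probes of terminals of $I^{(N)}$ need none.

(c) To open $b\in C$, we must select the hidden links that have an end of type $b$ and
find their types. Each hidden link independently becomes a \emph{candidate} with
probability $2/\mu$. A candidate \emph{survives} with probability
$\mu/x(C,C)=1/(1+\beta)$, where $\beta=x(R,R)/\mu\le1/6$. Although $\beta$ is unknown,
we can toss a coin with heads probability $\beta$. Select at most one row of $R$, each
with probability $1/\mu$, probe it, and report heads if the answer lies in $R$. Toss
this coin until the first tail. The number of heads is even with probability
$1/(1+\beta)$, as required.

For each survivor, toss a fair coin. On heads, probe row $b$ and accept the edge if its
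other end is in $C$. On tails, probe column $b$ and accept the edge if its other end is
in $C\setminus\{b\}$. If the row or column does not exist, reject. An accepted edge
gives the types of the link, and all other links stay hidden. Each pair in $C\times C$
that contains $b$ arises with exactly the probability found in item~2. An opening takes
$O(\Lambda/m)=O(\Psi)$ probes in expectation.

\item \emph{Accounting.} Let $T$ count the simulated probes, and let $Y$ count the
external answers at relays. Then $\E Y=O(Fm)$ and, by the martingale bound used above,
$\E(Y-T/N)_+=O(\sqrt{Fm})$. Each such answer causes at most two late draws from closed
types. The expected number of types ever opened is thus at most
\[
2\epsilon m+|V|\cdot 2k^2/N+2\E Y/k=O\bigl(m(\epsilon+F/\Psi^2)\bigr).
\]
So (c) costs $O(m(\epsilon\Psi+F/\Psi))$ probes in expectation. In (a) the expected
demand is $O(Fm)$ and the supply is Poisson with mean $\Phi m$. By the inequalities of
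Markov and Chebyshev, overflow or an abort has probability $O(\epsilon+F/\Phi)$.

Otherwise the simulation is exact. A hidden link is a component by itself and contains
no terminal. Every other link corresponds to a revealed edge of $I$. So $I$ is solved
whenever $I^{(N)}$ is. The errors in the saving sum to
$O(F\epsilon+F^2/\Phi+\epsilon\Psi+\sqrt{F/m})$, and
$\sqrt{F/m}\le\sqrt{F\epsilon}\le F/\Psi+\epsilon\Psi$.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sampling}]
Let $A$ be a large integer constant and $\Phi_h=A4^h$. We build instances $I_h$, with
parameters $m_h,D_h$ and $\epsilon_h\le\Phi_h^{-2}$, and bound
$s_h=\sav(I_h,\Phi_h,2^h)$.

The instance $I_0$ has one source and one sink, joined by $N_0=4A^2$ disjoint directed
paths through three relays each. Path edges have weight $1/N_0$, and each relay has a
loop of weight $1-1/N_0$. Solving $I_0$ requires both middle edges of some path. The
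free sample contains such a pair with probability at most $N_0(A/N_0)^2=1/4$. The
first $N_0/4$ probes reveal a middle edge with probability at most $1/4$. As
$m_0\le4N_0$, we get $s_0\le1-1/32$.

To form $I_{h+1}$, apply Lemma~\ref{lem:product} to $I_h$ with $K=\Phi_h^2$. The result
has $\epsilon\le2\Phi_h^{-2}$. Then apply Lemma~\ref{lem:shield} with
$\Phi=\Phi_h/3$, $\Psi=\Phi_{h+1}$ and $N=\Psi^6$, so that
$\epsilon_{h+1}\le1/N\le\Phi_{h+1}^{-2}$. We have
\[
m_h^2\le m_{h+1}\le\Phi_h^{O(1)}m_h^2,\qquad D_{h+1}\le D_h(Km_hN)^2 .
\]
Hence $\ln m_h$ and $\ln D_h$ are $O(2^h\ln A)$. For large $A$ this verifies the
hypothesis $\Psi\ge\ln m$. The two lemmas give $s_{h+1}\le2s_h+O(1/A)$, and so
$s_h\le2^h(1-1/32+O(1/A))$.

Given $B$, take the largest $h$ with $m_h,D_h\le B$, and put $F=2^h=\Theta(\log B)$.
Apply Lemma~\ref{lem:shield} twice more, with $\Phi=\Phi_h$. First use $\Psi=\Phi_h$ and
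$N=B^3$, which makes $\epsilon\le B^{-3}$. Then use $\Psi=B^2$ and $N=B^{12}$. These
steps add $O(1/A+1/B)$ to the saving.
\end{proof}

\section{The Lower Bound for Regular Graphs}\label{sec:graphs}

Turning the matrix of Theorem~\ref{thm:sampling} directly into a graph requires degree
$B^{O(1)}$, and so proves at best $\Omega(n\log d)$. To go further we nest many such
instances without increasing the degree. The few edges leaving each piece must then be
hard to locate.

\subsection{Opaque Boxes}

A \emph{box} is a random directed multigraph on \emph{atoms}, sources and sinks. An atom
has equally many out-slots and in-slots, a source has $d$ out-slots, and a sink has $d$
in-slots. Each edge occupies one out-slot and one in-slot. The unoccupied slots, which
all belong to atoms, are numbered and called \emph{ports}.

Each slot of an atom has an independent uniform \emph{threshold} in $[0,1]$. Each atom
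has a \emph{clock}, initially $0$. A \emph{player} knows the edges at the terminals, and
raises clocks continuously, one at a time. When a clock passes a threshold, the player
learns the slot together with its edge or its port number. The player may also
\emph{request} a port by number and learn its slot; this models arrival from outside.
A port that is first learned through a clock is \emph{found}. The \emph{load} is the
average of the clocks. The \emph{trivial box} is a single atom whose slots are all ports.

\begin{definition}
A box is \emph{$(\kappa,\eta)$-opaque} if some online simulator, playing on a trivial
box with the same port numbers, reproduces the exact law of any player's interaction
with the box, and has the following properties.
\begin{enumerate}
\item The player finds a port only if the simulator's clock has passed the threshold
of the port with that number.
\item With probability at least $1-\eta$, the simulator's clock never exceeds $\kappa$
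times the load.
\end{enumerate}
\end{definition}

Random wiring is almost perfectly opaque. We prove this in Appendix~\ref{app:wiring}.

\begin{lemma}\label{lem:wiring}
Let $\delta>0$ be sufficiently small. Take $\nu$ atoms with $c'$ slots on each side,
and let $c\le\delta^7\nu c'$. Join out-slots to in-slots by a uniform bijection, delete
$c$ uniformly chosen edges, and number the freed slots on each side independently at
random. The resulting box is $(1/(1-\delta),\eta)$-opaque, where
$\eta=O(\nu^2\delta^{-14})\exp(-\Omega(\delta^{14}c'/\nu^2))$.
\end{lemma}

\subsection{A Tower of Boxes}

Take $B$, $I$ and $F$ from Theorem~\ref{thm:sampling}. Assume $d\ge B^C$ for a
sufficiently large absolute constant $C$. In this section $o(1)$ refers to
$B\to\infty$. Set
\[
K=B^{10},\quad\nu=|V|K,\quad\delta=\frac1{2B},\quad c_1=\lceil d/K\rceil,\quad
c_2=\Bigl\lceil\frac{2c_1}{\delta^7\nu}\Bigr\rceil,\quad c=c_1+c_2\le2c_1 .
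\]
Let $\mathcal B_0$ be the trivial box with $c$ ports on each side. The box
$\mathcal B_{j+1}$ contains $\nu$ independent copies of $\mathcal B_j$, called
\emph{cells}, with $K$ cells assigned to each node of $I$. On each side of a cell, the
first $c_1$ ports are \emph{main} and the other $c_2$ are \emph{auxiliary}.

The auxiliary ports of all cells are wired as in Lemma~\ref{lem:wiring}, leaving $c$ on
each side as the ports of $\mathcal B_{j+1}$.

For each node, choose $Kc_1-d<K$ of its cells, and in each of them join one main out-port
to one main in-port. The node now has $d$ main ports on each side. Draw $x$ from $I$, let
$\Pi$ be a permutation matrix in its support, and put
\[
X=D\lfloor d/D\rfloor\,x+(d\bmod D)\,\Pi .
\]
This is an integer matrix with all row and column sums $d$. Create $X_{ab}$ edges from node
$a$ to node $b$, and assign their ends to the main ports of these nodes uniformly at random.
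For each source of $I$, join its $d$ main in-ports to a new source. Treat sinks symmetrically.

\begin{lemma}\label{lem:opaque}
For $j\le B$, the box $\mathcal B_j$ is $(2,e^{-B})$-opaque.
\end{lemma}
\begin{proof}
Suppose $\mathcal B_j$ is $(\kappa_j,\eta_j)$-opaque. From the viewpoint of one cell of
$\mathcal B_{j+1}$, the rest of the system is a player, and an edge discovered from its other
end is a request. So we may replace the cells, one at a time, by their simulators playing on
atoms. We generate the main edges and their thresholds ourselves, and apply
Lemma~\ref{lem:wiring} to the auxiliary slots. This gives
$\kappa_{j+1}=\kappa_j/(1-\delta)$ and $\eta_{j+1}=\nu\eta_j+\eta$. Since
$c_2\ge d/(K\nu)$, we have $\eta\le e^{-B^2}$. Starting from $\kappa_0=1$ and $\eta_0=0$, we
get $\kappa_j\le2$ and $\eta_j\le\nu^Be^{-B^2}\le e^{-B}$.
\end{proof}

A box is \emph{solved} when each component of the known edges has equally many sources and
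sinks. The \emph{cost} of a play is $d$ times the load. Put $f=F/10$ and $F_j=jf$. Let $S_j$ be
the supremum of $\E(F_j-T)_+$ over players on $\mathcal B_j$ who make no requests. Here $T$ is
the cost at which the box is solved, and $T=\infty$ if it is never solved or a port is found
first.

\begin{lemma}\label{lem:tower}
For $j\le B$, we have $S_j\le0.99F_j$.
\end{lemma}
\begin{proof}
As $S_0=0$, it suffices to prove $S_{j+1}\le S_j+\frac{63}{64}f+o(1)$ uniformly in $j<B$. Note
that $F_{j+1}=O(B\log B)$. Stop a player on $\mathcal B_{j+1}$ when the box is solved or the
cost reaches $F_{j+1}$. Let $T_\tau$ be the cost within cell $\tau$, and put
$H=\avg_\tau(T_\tau-F_j)_+$. A run that solves the box contributes at most
\begin{equation}\label{eq:split2}
\avg_\tau(F_j-T_\tau)_+ +(f-H)_+ .
\end{equation}
Replace the cells by atoms using Lemma~\ref{lem:opaque}. We abandon the run if the clock of
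some atom $\tau$ is about to exceed $2T_\tau/d$, which has probability at most $\nu e^{-B}$. All
these clocks then stay below $2\nu F_{j+1}/d\le1/2$. So each threshold is passed at rate at most
$2$ per unit of clock.

\emph{The inner term.} The expected number of thresholds passed is
$O(\nu cF_{j+1}/d)=O(\nu F_{j+1}/K)$. Including the cells joined to the new terminals, the
expected fraction of cells with a known port is $O(F_{j+1}/K+\epsilon)$. These contribute
$o(1)$ to~\eqref{eq:split2}. Every other cell must be solved with no port found or requested.
The first term therefore contributes at most $S_j+o(1)$.

\emph{The outer term.} An auxiliary threshold is passed with probability
$O(\nu c_2F_{j+1}/d)=O(F_{j+1}/B^3)$, and we discard this event. In the remaining runs, solving
the box requires the known edges of $X$ to solve $I$.

Raise the clocks of all $\nu$ atoms to $\phi=2F_j/d$ at the start, withholding the results from
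the simulators until their own clocks get there. This reveals each edge of $X$ independently with
probability $\phi'=2\phi-\phi^2$. Replacing these Bernoulli variables by Poisson variables changes
the law by at most $dm\phi'^2$ in total variation. Replacing $X$ by $dx$ changes it by at most
$2mD\phi'$ more. The result is a free sample from $x$ of rate $d\phi'\le4F_j\le B^2$.

Let $Y$ count the main thresholds passed afterwards. Its compensator is at most
\[
4c_1\sum_\tau(2T_\tau/d-\phi)_+=8c_1\nu H/d\le10mH .
\]
Thus $\E(Y-10mH)_+\le\sqrt{10mF_{j+1}}=o(m)$, because $m\ge1/\epsilon\ge B^3$.

When such a threshold uncovers a new edge of $X$, the edge is uniform among the unknown edges in
that row or column, and its far end is a uniform unused port of the far node. If $e$ edges are
known, the far node is within $(e+D)/d$ in total variation of the answer to a probe of $x$. The
expected number of edges that ever become known is $O(B^2m)$, so we may discard the event, of
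probability $O(B^{-2})$, that it exceeds $B^4m$. Since $d\ge B^C$, all the total variation errors
then sum to $O(B^{-2})$.

The run has now become an algorithm for $I$ that uses a free sample of rate at most $B^2$ and at
most $Y$ probes. As
\[
(f-H)_+\le\tfrac1{10}(F-Y/m)_+ +\frac{(Y-10mH)_+}{10m},
\]
the second term of~\eqref{eq:split2} contributes at most $\frac{63}{64}f+o(1)$.
\end{proof}

\subsection{From Boxes to Simple Graphs}

Fix $1\le L\le B$. In $\mathcal B_L$, join each out-port to the in-port with the same number,
and add $d-c$ loops at each atom. View the out-slots of each atom or source as a row, and the
in-slots of each atom or sink as a column. This gives a $d$-regular bipartite multigraph with at
most $2\nu^L$ rows.

Replace each row and each column by the standard gadget $K_{d,d-1}$. Attach its $d$ edges, now
called \emph{external}, to the $d$ vertices of the larger side by a uniform bijection. Order every
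adjacency array uniformly at random. The result $G_L$ is a simple $d$-regular bipartite graph with
at most $4d\nu^L$ vertices per side. Each of its perfect matchings uses exactly one external edge
at each gadget.

\begin{lemma}\label{lem:convert}
Suppose an algorithm knows the gadgets of $G_L$, and probes until the external edges it has seen
include a perfect matching of the gadgets. Then it makes $\Omega(d\nu^LF_L)$ probes in expectation.
\end{lemma}
\begin{proof}
Let $J$ be the number of external edges seen. Consider an array that contains an external entry,
and condition on all randomness except the rank of that entry in the order of probing. This rank is
uniform in $\{1,\dots,d\}$. If the algorithm would give up after $t\le d$ unsuccessful probes, it
reads the entry with probability $t/d$ and makes at least $t/2$ probes there in expectation. So the
expected total number of probes is at least $\frac d2\E J$.

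Now we turn the algorithm into a player. Give thresholds to the slots of the added loops as well. A
new external edge found from a given gadget is uniform among the unseen edges of that row or column.
We may take it to be the one whose slot has the smallest threshold, and raise the clock just far
enough to learn it. Edges at terminals are known to the player already.

If $e$ edges of a row or column have been seen, it has forced the clock no higher than $U_{(e)}$, the
$e$th smallest of its $d$ thresholds. A Chernoff bound gives
$\Pr[dU_{(e)}>2e+t]\le e^{-(2e+t)/8}$ for $t\ge0$, where the base of the exponential is Euler's number.
Hence $\E\max_e(dU_{(e)}-2e)_+=O(1)$. The player's expected final cost is therefore at most
$4\E J/\nu^L+O(1)$.

By the end, the player has solved $\mathcal B_L$ or found one of its ports. By Lemma~\ref{lem:opaque},
a port is found at cost below $F_L$ with probability $O(cF_L/d)+e^{-B}=o(1)$. By Lemma~\ref{lem:tower},
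the expected final cost is at least $(0.01-o(1))F_L$. As $F_L\to\infty$ with $B$, we get
$\E J=\Omega(\nu^LF_L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Increase $C$ so that $8\nu\le B^C$, and set
\[
\gamma=1/C,\qquad B=\lfloor\min\{d,n/d\}^{\gamma}\rfloor,\qquad
L=\min\Bigl\{B,\Bigl\lfloor\frac{\log(n/d)}{C\log B}\Bigr\rfloor\Bigr\}.
\]
If $B$ is below a large constant, the claimed bound is $\Omega(n)$, the time needed to write the output.
Otherwise $L\ge1$ and $8d\nu^L\le n$. Take as many independent copies of $G_L$ as leave at least $d$
vertices per side unused, and put any fixed $d$-regular bipartite graph on the remaining vertices. The
copies cover $\Omega(n)$ vertices.

Suppose an algorithm has worst-case expected time $T$ and success probability at least $2/3$. Run it,
and check that the external edges it outputs exist and form a perfect matching of the gadgets. Reading
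one array per row gadget suffices, so the check takes at most $n$ probes. Repeat until the check
succeeds. This takes at most $\frac32(T+n)$ probes in expectation.

Apply Lemma~\ref{lem:convert} to each copy, treating the other copies as private randomness. We obtain
$T+n=\Omega(nL\log B)$, and hence $T=\Omega(nL\log B)$. If $d\le n/d$, then
$L\log B=\Omega(\min\{d^\gamma,\log(n/d)\})$. If $d>n/d$, then already $\log B=\Omega(\log(n/d))$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:exc}}\label{app:exc}

Reversing paths shows that the expected number of walks leaving $u$ at time $t$ equals the
probability that the chain $\Pi^T$, started at $u$, first visits $X$ at time $t$. The sum over
$t$ is at most $1$. The expected number of entries to $u'$ is then at most
$\sum_u\Pi(u,u')=1$.

For the second part, $h=0$ on $X\setminus B$, $h=1$ on $B$, and $h=\Pi h$ outside $X$. The
entries of $h-\Pi h$ sum to zero. So the required expectation is
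\[
\sum_{u\in X\setminus B}(\Pi h)(u)=\sum_{u\in B}(h-\Pi h)(u)=h^T(I-\Pi)h
=\frac12\sum_{u,u'}\Pi(u,u')(h(u)-h(u'))^2 .
\]
This proves the lemma.\qed

\section{Proof of Lemma~\ref{lem:wiring}}\label{app:wiring}

\paragraph{The simulator.}
Call a slot \emph{unknown} if the player knows neither an edge at it nor that it is a port. Given
the history, the remaining ports and edges are arranged uniformly on the unknown slots. The
thresholds not yet passed are independent and uniform above their clocks. Fix a side, out or in.
Let $u_v$ be the number of unknown slots of atom $v$ on that side, let $U=\sum_vu_v$, and let $s_v$
be the clock of $v$. While $s_v$ rises, each unknown port on that side is found at rate
\[
\frac{u_v}{(1-s_v)U}.
\]
Let $\lambda$ be the larger of the rates for the two sides. The simulator raises its own clock $s$
according to $ds/(1-s)=\lambda\,ds_v$. When it passes the threshold of an unknown port, it declares
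the port found with probability equal to the rate for that side divided by $\lambda$, and in that case
places it at a uniform unknown slot of $v$ on that side. It generates all other events at their correct
rates using private randomness. These include edges, answers to requests, and the later finding of
ports whose thresholds it has already passed.

Let $\theta=1-\avg_vs_v$. When $\theta$ reaches $\delta$, the simulator raises $s$ to $1$. The
simulation is exact and has the first property of opacity. Once $\theta\le\delta$, we also have
$s\le(1-\theta)/(1-\delta)$. It remains to prove this inequality while $\theta>\delta$.

\paragraph{A property of the wiring.}
Except with probability $\eta$, the following hold.
\begin{enumerate}
\item Each atom has at most $2\delta^7c'$ ports on each side.
\item For all atoms $v,v'$ and all $t,t'\in[0,1]$, the number of edges of the bijection from $v$ to $v'$
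whose two thresholds exceed $t$ and $t'$ is $\frac{c'}\nu\bigl((1-t)(1-t')\pm O(\delta^7)\bigr)$.
\item For each atom and side, the number $N(t)$ of thresholds above $t$ satisfies
$\int_{1-\delta^4}^1\frac{N(t)}{1-t}\,dt\le2\delta^4c'$.
\end{enumerate}
The first two follow from Hoeffding's bounds for hypergeometric and binomial variables. For the second,
take a union bound over a grid of mesh $\delta^7$ and use monotonicity in $t$ and $t'$. The integral in
the third is a sum of $c'$ independent terms. Each is a standard exponential variable with probability
$\delta^4$ and zero otherwise, so a Chernoff bound applies.

\paragraph{The simulator's clock.}
By items 1 and 2, at all times and on both sides,
\[
u_v=c'\bigl((1-s_v)\theta\pm O(\delta^7)\bigr),\qquad U=\nu c'\bigl(\theta^2\pm O(\delta^7)\bigr).
\]
Suppose $\theta>\delta$. If $s_v\le1-\delta^4$, then $\lambda\le(1+O(\delta^2))/(\nu\theta)$. Since
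$d\theta=-ds_v/\nu$, these periods contribute at most $(1+O(\delta^2))\ln(1/\theta)$ to $-\ln(1-s)$.

By item 3 and $U\ge\nu c'\delta^2/2$, the period in which one clock exceeds $1-\delta^4$ contributes
$O(\delta^2/\nu)$. At most $2\nu(1-\theta)\le2\nu\ln(1/\theta)$ clocks have come that far. Hence
$1-s\ge\theta^{1+O(\delta^2)}$, and Bernoulli's inequality gives
\[
s\le(1+O(\delta^2))(1-\theta)\le\frac{1-\theta}{1-\delta}.
\]
The value of $s$ is a function of the player's history, which has the same law in the real and the
simulated interaction. So this bound holds in the simulation with probability at least $1-\eta$.\qed

\end{document}
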